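\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}

\begin{document}

\title[Flow by small powers of $K$]{Collapse and limiting shapes for the flow by small powers of the Gauss curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a convex hypersurface in $\R^{n+1}$ moving by a power $0<\alpha<\frac1{n+2}$ of its Gauss curvature either converges after rescaling to a soliton, or degenerates at a polynomial rate. The second alternative holds for an open dense set of initial data, which contains all sufficiently eccentric bodies. For arbitrary plane curves, and for $O(l)\times O(k)$-invariant hypersurfaces in every dimension, we show that the degenerating solutions converge after linear rescaling to a universal self-affine shape.
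\end{abstract}

\maketitle

\section{Introduction}

This paper is about smooth, closed, uniformly convex hypersurfaces $X(\cdot,\tau):M\to\R^{n+1}$ which move by
\begin{equation}\label{flow}
\frac{\partial X}{\partial\tau}=-K^\alpha\nu,\qquad 0<\alpha<\frac1{n+2},
\end{equation}
where $K$ is the Gauss curvature and $\nu$ the outer unit normal. For any positive power, the enclosed bodies $\Omega_\tau$ shrink to a point at a finite time $T$ \cite{Tso,Ch85}. We take this point as the origin, and ask what shape $\Omega_\tau$ has as $\tau\to T$. A \emph{soliton} is a body which shrinks homothetically. We write $\rho_+$ and $\rho_-$ for the outer and inner radii of a body, put $\cR=\rho_+/\rho_-$, and say that a solution \emph{collapses} if $\cR(\Omega_\tau)\to\infty$.

The question goes back to Firey \cite{Fi}, and it has been answered for $\alpha\ge\frac1{n+2}$. For $\alpha=\frac1{n+2}$ the limits are ellipsoids \cite{A96}. For larger powers, convergence to a soliton was proved by Andrews \cite{A00}, Guan and Ni \cite{GN}, and in the full range by Andrews, Guan and Ni \cite{AGN}. Brendle, Choi and Daskalopoulos \cite{BCD} then showed that the soliton is round.

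Much less is known in the range \eqref{flow}. Solutions for which $\cR$ stays bounded converge to solitons \cite{A00,A97}, and these need not be round; see \cite{AR,LL,Ra} for recent results on existence and uniqueness. For $n=1$, Andrews classified the solitons and showed that the isoperimetric ratio is generically unbounded \cite{A02,A03}. In \cite{AGN} it is predicted that this is generic in every dimension, and it is conjectured that every sufficiently eccentric body degenerates. As far as we know, the shape of the degenerating solutions had not been determined even for curves.

We confirm both predictions, and determine the shape in two cases.
\begin{enumerate}
\item Every solution either converges to a soliton or collapses at a polynomial rate. It collapses whenever $\cR$ exceeds a constant depending only on $n$ and $\alpha$ (Theorem \ref{dich}).
\item The collapsing initial data form an open dense set, although every body has a linear image which does not collapse (Theorem \ref{generic}).
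\item Every collapsing curve, and every collapsing $O(l)\times O(k)$-invariant hypersurface ($k+l=n+1$), converges after linear rescaling to a body depending only on $k$, $l$ and $\alpha$. The radii $\rho_\pm$ decay with two different universal exponents (Theorem \ref{shape}).
\end{enumerate}
Together with \cite{A03}, the third result completes the list of limiting shapes of convex curves (Corollary \ref{curves}). We do not identify the limiting shape for $n\ge2$ without symmetry.

The starting point is a set of affine invariant estimates which do not deteriorate as the body degenerates (Proposition \ref{bounds}). An identity of Kazdan--Warner type then bounds from below the production of the entropy of \cite{A97,AGN}. On solitons this identity is the known isotropy condition (see \cite{AR}). For the second result we add translations to the convexity of the entropy along linear orbits, due to Andrews and Rajpal \cite{AR}. We carry the resulting instability back to the initial time by backward uniqueness, a device familiar from generic mean curvature flow \cite{CM}. The degree argument in Section \ref{sec:gen} is in the spirit of Guang, Li and Wang \cite{GLW}.

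The main new step is the classification of the blow-ups of collapsing solutions (Theorem \ref{liouville}). They solve a degenerate anisotropic flow on which the entropy drifts without bound. In place of the entropy we use the larger symmetry group of this flow, through a sliding argument \cite{BN} for the number of intersections \cite{Ma,Ang}. The outcome resembles the self-similarity of the second kind found in fast diffusion \cite{GP}.

\section{The entropy and the position of the origin}

Throughout the paper
\[
N=n+1,\qquad \beta=\frac1\alpha,\qquad q=\beta-n-2>0,
\]
so that $\beta-1=N+q$. Unless the context indicates otherwise, $c$ and $C$ are positive constants depending only on $n$ and $\alpha$, and $a\asymp b$ means $ca\le b\le Ca$.

Let $\Omega$ be a convex body of volume $V$, let $u_z$ be its support function about an interior point $z$, and let $P$ be the polar body of $\Omega-z$. Put
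\begin{equation}\label{Z}
Z(\Omega,z)=\int_{\bS^n}u_z^{1-\beta}\,d\theta=(N+q)\int_P|w|^q\,dw .
\end{equation}
The entropy of \cite{AGN} about $z$ is $-\frac1{N+q}\log(Z/|\bS^n|)$.

\begin{lemma}\label{Zlower}
For every $x\in\bS^n$,
\[
Z(\Omega,z)\ge c\,\frac{|P|}{\rho_-^{q}}\ge\frac{c}{\rho_-^q\,V}\cdot\frac{u_z(x)+u_z(-x)}{u_z(x)} .
\]
\end{lemma}

\begin{proof}
Let $w_0$ be a point of $P$ of largest norm. Then $|w_0|=1/\min u_z\ge1/\rho_-$, and $|w|\ge|w_0|/2$ on $\frac34w_0+\frac14P\subset P$. This gives the first inequality.

The second amounts to $|P|V\ge c\,(u_z(x)+u_z(-x))/u_z(x)$, which is affine invariant. By John's theorem we may assume that $\Omega$ lies between concentric balls of radii $1$ and $N$. Then all widths are at most $2N$, and $P$ contains the ball of radius $1/(2N)$ and the point $x/u_z(x)$. Hence $|P|\ge c/u_z(x)$.
\end{proof}

Now let $\Omega$ be smooth and uniformly convex, take $z$ as the origin, and write $u=u_z$. The point with normal $x$ is $X=ux+\bar\nabla u$, and $1/K=\det A[u]$, where $A[u]=\bar\nabla^2u+u\bar g$. Set
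\[
f=\frac{K^\alpha}{u},\qquad d\sigma=\frac{u}{NVK}\,d\theta .
\]
Then $\sigma$ is a probability measure, and $Z=NV\int f^\beta d\sigma$.

\begin{lemma}\label{KW}
For a unit vector $e$, let $\ell=\langle x,e\rangle$ and $\xi=\langle X,e\rangle\,\ell/u$. Then
\[
\int\xi\,d\sigma=\frac1N,\qquad
\frac{\int\xi f^\beta d\sigma}{\int f^\beta d\sigma}=\frac1{N+q}\Big(1+\frac qZ\int_{\bS^n}\ell^2u^{1-\beta}d\theta\Big).
\]
\end{lemma}

\begin{proof}
The first identity is the divergence theorem on $\Omega$. For the second, use $\langle X,e\rangle=u\ell+\langle\bar\nabla u,\bar\nabla\ell\rangle$ and $\frac12\bar\Delta\ell^2=1-N\ell^2$. Integration by parts gives
\[
\int_{\bS^n}\xi u^{1-\beta}d\theta=\int_{\bS^n}\Big(\ell^2+\frac{1-N\ell^2}{N+q}\Big)u^{1-\beta}d\theta .\qedhere
\]
\end{proof}

\section{Affine invariant bounds for the solutions}

In the Gauss map parametrization, \eqref{flow} reads $u_\tau=-K^\alpha$. As long as the base point is interior, we therefore have
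\begin{equation}\label{der}
\frac{d}{d\tau}\log V=-N\int f\,d\sigma,\qquad
\frac{d}{d\tau}\log Z=(N+q)\frac{\int f^{1+\beta}d\sigma}{\int f^\beta d\sigma}.
\end{equation}
By the Harnack inequality \cite{Ch91,A94}, $\tau^{n\alpha/(1+n\alpha)}K^\alpha(x,\tau)$ is nondecreasing in $\tau$ for each normal $x$. In particular
\begin{equation}\label{harnack}
K^\alpha(x,\tau_1)\le2K^\alpha(x,\tau_2)\qquad\text{for }T/2\le\tau_1\le\tau_2<T .
\end{equation}

\begin{proposition}\label{bounds}
Let $u$ be the support function of $\Omega_\tau$ about the final point. With constants depending only on $n$ and $\alpha$,
\begin{equation}\label{b1}
(T-\tau)^\beta\asymp\rho_-^qV^2,\qquad Z(\Omega_\tau,0)\asymp\frac1{\rho_-^qV},\qquad u(-x,\tau)\le C_0\,u(x,\tau)
\end{equation}
for $0\le\tau<T$, and
\begin{equation}\label{b2}
c_0\le(T-\tau)\frac{K^\alpha}{u}\le2\qquad\text{for }3T/4\le\tau<T .
\end{equation}
\end{proposition}

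\begin{proof}
Let $z\in\operatorname{Int}\Omega_{\tau_2}$ and $Y=Z(\Omega_\tau,z)/(NV)=\int f^\beta d\sigma$. For $\tau\le\tau_2$, \eqref{der} and H\"older's inequality give $(\log Y)'\ge(\beta-1)Y^\alpha$, that is, $(Y^{-\alpha})'\le-(1-\alpha)$. Hence
\begin{equation}\label{exit}
Z(\Omega_{\tau_1},z)\le C\,V(\tau_1)\,(\tau_2-\tau_1)^{-\beta}\qquad(\tau_1<\tau_2).
\end{equation}

Let $E\subset\Omega_\tau$ be the John ellipsoid, with semi-axes $a_1\le\dots\le a_N$. About its centre, $K_E=u_E^{n+2}/\prod a_i^2$. Thus $K_E^\alpha\le\mu u_E$, where $\mu=(a_1^q\prod a_i^2)^{-\alpha}$. The dilates $\lambda E$ with $\lambda'=-\mu\lambda^{-n\alpha}$ are therefore inner barriers. It follows that $T-\tau\ge c/\mu$, or
\[
(T-\tau)^\beta\ge c\rho_-^qV^2 .
\]
Combining this with Lemma \ref{Zlower}, and with \eqref{exit} for $z=0$ and $\tau_2\to T$, we get
\[
\frac{c}{\rho_-^qV}\Big(1+\frac{u(-x)}{u(x)}\Big)\le Z(\Omega_\tau,0)\le\frac{CV}{(T-\tau)^\beta}\le\frac{C}{\rho_-^qV}.
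\]
This proves \eqref{b1}.

Since $u(x,\tau)=\int_\tau^TK^\alpha$, the upper bound in \eqref{b2} follows from \eqref{harnack}. For the lower bound put $\tau_1=2\tau-T\ge T/2$. If $z\in\operatorname{Int}\Omega_\tau$, then \eqref{exit}, \eqref{b1} and Lemma \ref{Zlower}, all applied at time $\tau_1$, show that $u_z(x,\tau_1)$ is at least a fixed fraction of the width of $\Omega_{\tau_1}$ in the direction $x$. Let $z$ tend to $X(x,\tau)$. Then
\[
c\,u(x,\tau)\le u(x,\tau_1)-u(x,\tau)\le2(T-\tau)K^\alpha(x,\tau),
\]
where the last step is again \eqref{harnack}.
\end{proof}

From now on $E_\tau$ is the John ellipsoid of $\Omega_\tau\cap(-\Omega_\tau)$. It is centred at the origin and inherits the linear symmetries of $\Omega_\tau$. By \eqref{b1},
\begin{equation}\label{ell}
E_\tau\subset\Omega_\tau\subset CE_\tau .
\end{equation}
Comparison with the solutions starting from $(1\pm\ep)\Omega_0$ shows that $T$, the final point and $\Omega_\tau$ depend continuously on $\Omega_0$ in the Hausdorff distance.

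\section{Convergence or collapse}

\begin{theorem}\label{dich}
There are $R,\delta>0$, depending only on $n$ and $\alpha$, such that each solution of \eqref{flow} satisfies exactly one of the following.
\begin{enumerate}
\item[(a)] $\cR(\Omega_\tau)\le R$ for all $\tau$, and $\Omega_\tau$, rescaled about the final point to fixed volume, converges in $C^\infty$ to a smooth uniformly convex soliton.
\item[(b)] For all $\tau$ close to $T$,
\[
\cR(\Omega_\tau)\ge(T-\tau)^{-\delta},\qquad \max K(\cdot,\tau)\ge(T-\tau)^{-\frac n{1+n\alpha}-\delta}.
\]
\end{enumerate}
In particular, every initial body with $\cR>R$ collapses.
\end{theorem}

On a soliton $K$ is of order $(T-\tau)^{-n/(1+n\alpha)}$, so in case (b) the singularity is of type II. For the proof we use the time variable $t=\frac1N\log(V(0)/V(\tau))$ and the scale invariant quantity
\[
\cF=\frac1q\log\big(Z(\Omega_\tau,0)\,V^{1+q/N}\big).
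\]
By \eqref{b1}, $|\cF-\log(V^{1/N}/\rho_-)|\le C$. Since $c\rho_+\rho_-^n\le V\le C\rho_-\rho_+^n$, it follows that
\begin{equation}\label{FR}
\tfrac1N\log\cR-C\le\cF\le\log\cR+C .
\end{equation}

\begin{lemma}\label{prod}
We always have $d\cF/dt\ge0$. There is $R_0=R_0(n,\alpha)$ such that $d\cF/dt\ge c$ whenever $\cR\ge R_0$.
\end{lemma}

\begin{proof}
Let $g$ be the multiple of $f$ with $\int g^\beta d\sigma=1$. Then $\int g\,d\sigma\le1\le\int g^{1+\beta}d\sigma$, and $1-g\ge\alpha(1-g^\beta)$ where $g\le1$. By \eqref{der},
\begin{align*}
\frac q{N+q}\frac{d\cF}{dt}&=\frac{\int g^{1+\beta}d\sigma}{\int g\,d\sigma}-1\ge\int(g-1)(g^\beta-1)\,d\sigma\\
&\ge\alpha\int(1-g^\beta)_+^2\,d\sigma\ge\frac\alpha4\Big(\int|1-g^\beta|\,d\sigma\Big)^2 .
\end{align*}

Apply Lemma \ref{KW} with $e$ along the longest axis of $E_\tau$. By \eqref{ell}, $|\langle X,e\rangle|\le C\rho_+$, while every $w\in P$ satisfies $|\langle w,e\rangle|\le C/\rho_+$ and $|w|\le C/\rho_-$. Since $x/u\in P$, this gives $|\xi|\le C$. With $s=\min\{q,2\}$ we also obtain, using Lemma \ref{Zlower},
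\[
\int_{\bS^n}\ell^2u^{1-\beta}d\theta\le(N+q)\int_P|w|^{q-s}|\langle w,e\rangle|^s\,dw\le C\frac{|P|}{\rho_-^q}\cR^{-s}\le CZ\,\cR^{-s}.
\]
For large $\cR$ the right side is at most $Z/(2N)$. Lemma \ref{KW} then yields
\[
C\int|1-g^\beta|\,d\sigma\ge\int\xi\,(1-g^\beta)\,d\sigma\ge\frac1N-\frac{1+q/(2N)}{N+q}=\frac q{2N(N+q)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{dich}]
By \eqref{FR} there is $F_0$ such that $\cF\ge F_0$ implies $\cR\ge R_0$. If $\cF<F_0$ at all times, then $\cR\le R$ by \eqref{FR}. It is known that a solution of \eqref{flow} with bounded $\cR$ converges smoothly, after rescaling, to a uniformly convex soliton (\cite{A00,A97}; see also \cite[Sections 1 and 6]{AGN}). This is case (a).

Otherwise Lemma \ref{prod} gives $\cF\ge ct$ for large $t$. By \eqref{b1},
\[
\beta\log\frac1{T-\tau}=(2N+q)t+q\cF+O(1)\le C\cF
\]
for large $t$, and \eqref{FR} gives the bound for $\cR$. Finally, \eqref{b1} implies $(T-\tau)^\beta\le C\rho_+^{\beta+n}\cR^{-(q+2)}$. Hence, by \eqref{b2},
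\[
\max K^\alpha\ge\frac{c\rho_+}{T-\tau}\ge c\,(T-\tau)^{-\frac{n\alpha}{1+n\alpha}}\,\cR^{\frac{q+2}{\beta+n}}.
\]
After decreasing $\delta$ we obtain (b).
\end{proof}

\section{Instability of solitons and generic collapse}\label{sec:gen}

We regard the smooth uniformly convex bodies, through their support functions, as an open subset of $C^\infty(\bS^n)$.

\begin{theorem}\label{generic}
The initial bodies which collapse form an open dense set in the $C^\infty$ topology. On the other hand, for every initial body $\Omega_0$ there is $L\in SL(n+1)$ such that $L\Omega_0$ does not collapse.
\end{theorem}

The proof rests on two lemmas. Put $s=-\frac1{1+n\alpha}\log((1+n\alpha)(T-\tau))$ and $\hat u=e^su$, where $u$ is taken about the final point. Then
\begin{equation}\label{norm}
\hat u_s=\hat u-(\det A[\hat u])^{-\alpha}.
\end{equation}
In case (a), $\hat u$ converges smoothly to a stationary solution $u_*$. The linearization of \eqref{norm} at $u_*$ is
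\[
\cL\phi=\alpha u_*\,(A[u_*]^{-1})^{ij}A_{ij}[\phi]+\phi .
\]
It is self-adjoint for the inner product $(\phi,\psi)=\int\phi\psi\,u_*^{-1-\beta}d\theta$.

\begin{lemma}\label{index}
Counted with multiplicity, $\cL$ has at least $N+1+\frac{n(n+3)}2$ positive eigenvalues.
\end{lemma}

\begin{proof}
The soliton $\Omega_*$ is a critical point of $J=V+Z(\cdot,0)/(N+q)$, and $(\cL\phi,\phi)=\alpha D^2J(\phi,\phi)$. For $B$ symmetric and trace-free and $z\in\R^N$, consider the bodies $e^{\ep B}(\Omega_*+\ep z)$. Their volume is constant, and their support functions have derivative $\phi=\langle BX+z,x\rangle$ at $\ep=0$. By \eqref{Z},
\[
Z=\int_{\bS^n}|e^{-\ep B}x|^q\,\big(u_*+\ep\langle z,x\rangle\big)^{1-\beta}d\theta .
\]
The integrand is log-convex in $\ep$. Therefore
\[
\frac{d^2Z}{d\ep^2}\Big|_{\ep=0}\ge\int_{\bS^n}\Big(q\langle Bx,x\rangle+(\beta-1)\frac{\langle z,x\rangle}{u_*}\Big)^2u_*^{1-\beta}d\theta .
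\]
Comparing $x$ with $-x$, we see that this is positive unless $B=0$ and $z=0$. So $(\cL\phi,\phi)$ is positive definite on a space of dimension $N+\frac{n(n+3)}2$. This space is orthogonal to $u_*$, since $(\phi,u_*)$ is the first variation of the volume. Finally, $\cL u_*=(1+n\alpha)u_*$.
\end{proof}

Write $\phi=\phi_++\phi_-$, where $\phi_+$ is the projection onto the positive eigenspaces, and let $Q(\phi)=\|\phi_+\|^2-\|\phi_-\|^2$.

\begin{lemma}\label{cone}
There is $\ep=\ep(u_*)>0$ with the following property. If two solutions of \eqref{norm} stay within $\ep$ of $u_*$ in $C^3$ for all $s\ge s_0$, then their difference $\phi$ satisfies $Q(\phi(s_0))\le0$.
\end{lemma}

\begin{proof}
We have $\phi_s=\cL\phi+\mathcal P\phi$, where $\mathcal P$ is a second order operator whose coefficients are $O(\ep)$ in $C^1$. Let $\lambda$ be the least positive eigenvalue of $\cL$. With constants depending on $u_*$,
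\begin{align*}
\tfrac12(Q'-\lambda Q)&=\big((\cL-\tfrac\lambda2)\phi_+,\phi_+\big)+\big((\tfrac\lambda2-\cL)\phi_-,\phi_-\big)+(\mathcal P\phi,\phi_+-\phi_-)\\
&\ge(c-C\ep)\big(\|\phi_+\|_{H^1}^2+\|\phi_-\|_{H^1}^2\big)\ge0 .
\end{align*}
If $Q(\phi(s_0))$ were positive, $\phi$ would be unbounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
A solution collapses exactly when $\cR(\Omega_\tau)>R$ for some $\tau$, and this is an open condition.

Cover the stationary solutions of \eqref{norm} by countably many open $C^3$ balls, with stationary centres $u_j$ and radii $\ep(u_j)$. Let $\mathcal B_{j,m}$ be the set of initial data for which $\|\hat u-u_j\|_{C^3}\le\ep(u_j)$ whenever $(1-\frac1m)T<\tau<T$. These sets are closed, and by Theorem \ref{dich} they cover the data which do not collapse. By Baire's theorem, density follows once we show that each has empty interior.

Suppose that $u_0$ is an interior point of $\mathcal B_{j,m}$, and fix $\tau_0\in((1-\frac1m)T,T)$, where $T=T(u_0)$. Let $\mathcal S$ be the solution operator, from time $0$ to time $\tau_0$, of the linearization of $u_\tau=-K^\alpha$ along the solution starting from $u_0$. Its adjoint is injective, by backward uniqueness for linear parabolic equations with smooth coefficients \cite{LM}. So $\mathcal S(C^\infty)$ is dense in $L^2$. By Lemma \ref{index} there is a subspace $W\subset C^\infty$ of dimension $N+2$ on which $Q\circ\mathcal S$ is positive definite, where $Q$ is the form associated with $u_j$.

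The final time and the final point define a continuous map into $\R^{N+1}$. By the Borsuk--Ulam theorem, each small sphere in $W$ contains a point $\varphi$ such that the solutions starting from $u_0+\varphi$ and $u_0-\varphi$ have the same final time and final point. These two solutions are therefore normalized in the same way. At time $\tau_0$ their difference is $2\mathcal S\varphi+o(|\varphi|)$, on which $Q$ is positive. This contradicts Lemma \ref{cone}.

For the last assertion, let $B$ range over the symmetric trace-free matrices. Let $\Omega^B_t$ be the solution starting from $e^B\Omega_0$, in the time variable $t$, and let $M_t(B)$ be the trace-free part of its covariance matrix. If $M_t(B)=0$, then $\cR(\Omega^B_t)\le C$. By \eqref{FR} and the monotonicity of $\cF$, this forces $\cR\le C$ on the whole interval $[0,t]$. So on a large sphere $|B|=\Lambda$, none of the maps $M_t$ vanishes.

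On this sphere $M_0$ has degree one. Indeed, deforming the covariance matrix of $\Omega_0$ to the identity deforms $M_0(B)$ to the trace-free part of $e^{2B}$, and $\operatorname{tr}(Be^{2B})>0$. Hence each $M_t$ has a zero $B_t$ with $|B_t|<\Lambda$. If $B$ is a limit point of $B_t$ as $t\to\infty$, then $\cR(\Omega_t^B)\le C$ for all $t$.
\end{proof}

\section{The limiting flow}

Write $\R^{n+1}=\R^l\times\R^k$ with $k,l\ge1$, and $w=(w',w'')$. We treat two cases together:
\begin{enumerate}
\item[(P)] $n=k=l=1$, and no symmetry is assumed;
\item[(R)] $n\ge2$, and all bodies are $O(l)\times O(k)$-invariant.
\end{enumerate}
In case (R), the short axes of $E_\tau$ for a collapsing solution eventually lie in one fixed factor, by continuity. We take this factor to be $\R^k$.

\begin{theorem}\label{shape}
There are an $O(l)\times O(k)$-invariant convex body $\Sigma$ and exponents
\[
0<\gamma_1<\frac1{1+n\alpha}<\gamma_2,\qquad 2l\gamma_1+(2k+q)\gamma_2=\beta,
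\]
depending only on $k$, $l$ and $\alpha$, with the following property. For every collapsing solution in case {\rm(P)} or {\rm(R)}, there are linear maps $L_\tau$ such that $L_\tau\Omega_\tau\to\Sigma$ in the Hausdorff distance as $\tau\to T$. Moreover
\[
\rho_+(\Omega_\tau)=(T-\tau)^{\gamma_1+o(1)},\qquad\rho_-(\Omega_\tau)=(T-\tau)^{\gamma_2+o(1)}.
\]
Where $\nu'$ and $\nu''$ are nonzero, $\partial\Sigma$ is smooth and satisfies
\begin{equation}\label{profile}
|\nu''|^{q\alpha}K^\alpha=\gamma_1\langle X',\nu'\rangle+\gamma_2\langle X'',\nu''\rangle .
\end{equation}
\end{theorem}

By \eqref{profile}, the Gauss curvature of $\Sigma$ blows up like $|\nu''|^{-q}$. In particular $\Sigma$ is not an ellipsoid. The proof occupies the rest of the paper.

Extend support functions to $\R^N$ with degree one, and set
\[
\cM[u](w)=|w|^{-n-2}\det A[u](w/|w|).
\]
The standard transformation law of the curvature function is $\cM[u\circ L]=(\det L)^2\,\cM[u]\circ L$ for $L\in GL(N)$. Consider, for $0\le\ep\le1$, the equation
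\begin{equation}\label{lim}
(-u_\tau)^\beta\,\cM[u]=\big(|w''|^2+\ep^2|w'|^2\big)^{q/2}.
\end{equation}
For $\ep=1$ it is \eqref{flow}. For $\ep=0$ we call it the \emph{limiting flow}.

Fix unit vectors $e'\in\R^l$ and $e''\in\R^k$. Then $u$ is determined by its values at $(\cos\vt\,e',\sin\vt\,e'')$ for $\vt\in\Gamma$, where $\Gamma$ is the circle in case (P) and $[0,\frac\pi2]$ in case (R). There are two \emph{singular directions}: $0$ and $\pi$ in case (P), and $0$ and $\frac\pi2$ in case (R). The components of their complement in $\Gamma$ are the \emph{regular arcs}.

Let $\cA$ be the class of continuous families of positive support functions $u(\cdot,\tau)$, $\tau<0$, such that:
\begin{enumerate}
\item[(A1)] each $u(\cdot,\tau)$ is differentiable for $w\ne0$, and on the regular arcs $u$ is a smooth solution of the limiting flow with $A[u]>0$;
\item[(A2)] $u(-w,\tau)\le C_0u(w,\tau)$, and $c_0\le\tau u_\tau/u\le2$ on the regular arcs.
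\end{enumerate}
Here $c_0$ and $C_0$ are the constants of Proposition \ref{bounds}. By (A2), the bodies shrink to the origin as $\tau\to0$. By convexity, the spatial gradient $Du$ is continuous in $(w,\tau)$ for $w\neq0$.

Let $G$ be the group of linear maps
\[
g(X',X'')=(aX',\,bX''+pX'),\qquad a,b>0,
\]
where $p\in\R$ in case (P), and the term $pX'$ is absent in case (R). It acts on $\cA$ by
\[
(g\cdot u)(w,\tau)=u\big(g^Tw,\tau/\chi(g)\big),\qquad\chi(g)=(a^{2l}b^{2k+q})^\alpha .
\]
The subgroup $H=\{\chi=1\}$ acts without changing time.

\begin{lemma}\label{compact}
Every $u\in\cA$ has an $H$-image which is \emph{normalized}, in the sense that $c\le u(\cdot,-1)\le C$ on $\bS^n$.

Let $u_j$ be normalized solutions of \eqref{lim} with parameters $\ep_j\to0$ (possibly zero), defined on intervals exhausting $(-\infty,0)$, and otherwise as in {\rm(A1)} and {\rm(A2)}. Then a subsequence converges to an element of $\cA$, in $C^1(\bS^n)$ locally uniformly in time.
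\end{lemma}

\begin{proof}
The group $G$ is transitive on centred ellipsoids (invariant ones, in case (R)). As in \eqref{ell}, some $g\in G$ therefore maps the body at time $-1$ to one between the balls of radii $1$ and $C$. This is the body of $v=g\cdot u$ at time $-\chi(g)$. By (A1) the singular directions carry no surface area, so by (A2) its volume is
\[
\frac1N\int_{\bS^n}v\,|w''|^q(-v_\tau)^{-\beta}d\theta\asymp\chi(g)^\beta .
\]
Thus $\chi(g)\asymp1$, and a bounded dilation of $g$ belongs to $H$.

For the second statement fix a compact time interval, on which the constants may now depend. By (A2), $u_j$ and $-\partial_\tau u_j$ are bounded above and below. Dropping the index, write $Du=(y_1e',y_2e'')$ and $r=u_{\vt\vt}+u$. Then $(y_1,y_2)_\vt=r(-\sin\vt,\cos\vt)$, and \eqref{lim} gives
\[
c|\sin\vt|^q\le r\Big(\frac{y_1}{\cos\vt}\Big)^{l-1}\Big(\frac{y_2}{\sin\vt}\Big)^{k-1}\le C .
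\]
The factors in the middle are the principal radii. In case (P) this bounds $r$ from above, and from below on compact subarcs of the regular arcs.

In case (R) we have $0\le y_i\le C$ and $y_2(0)=y_1(\frac\pi2)=0$. Moreover
\[
(y_2^k)_\vt\ge c\cos^l\!\vt\,\sin^{k-1+q}\!\vt,\qquad-(y_1^l)_\vt\ge c\cos^{l-1}\!\vt\,\sin^{k+q}\!\vt .
\]
So $y_2$ is bounded below away from $0$, and $y_1$ away from $\frac\pi2$. The upper inequality then gives $y_2\le C\sin\vt$ and $y_1\le C\cos\vt$. Again all radii are bounded above and below on compact subarcs.

On these subarcs the equation is concave and uniformly parabolic, so the interior estimates of Krylov \cite{Kr} and Schauder give smooth subconvergence. The upper bounds just obtained make the limit differentiable in the singular directions. Convergence of the gradients follows from convexity.
\end{proof}

In the next three lemmas, a \emph{solution} means a translate in space and time of an element of $\cA$. In case (R) only time translations are allowed.

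\begin{lemma}\label{comp}
Let $u,v$ be solutions on $[\tau_1,\tau_2]$, and let $D$ be relatively open in $\Gamma\times(\tau_1,\tau_2]$. If $v\le u$ on $\overline D\setminus D$, then $v\le u$ in $D$.
\end{lemma}

\begin{proof}
After a common translation, $v>0$ and $-v_\tau/v$ is bounded. Put
\[
\tilde v=\lambda v+\eta(|w'|+|w''|),\qquad\lambda=1-\ep e^{\Lambda(\tau-\tau_2)},
\]
where $0<\ep\le\frac12$, and $\eta>0$ is so small that $\tilde v<v$. Suppose that $\tilde v$ reaches $u$ in $D$, and consider a point where this first happens. There $w'$ and $w''$ are nonzero, since otherwise $\tilde v$ has a convex corner, while $u$ is differentiable. So $A[u]\ge\lambda A[v]$ and $u_\tau\le\tilde v_\tau$ at this point, which gives
\[
\lambda(-v_\tau)+\Lambda(1-\lambda)v\le-u_\tau\le\lambda^{-n\alpha}(-v_\tau).
\]
This is impossible if $\Lambda$ is large, independently of $\ep$ and $\eta$. Now let $\eta\to0$, and then $\ep\to0$.
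\end{proof}

A \emph{multiple zero} of $\phi=u-v$ is a point where $\phi=\phi_\vt=0$. In case (R), every zero in a singular direction is multiple. The following substitute for Hopf's lemma uses the symmetries of the limiting flow as barriers.

\begin{lemma}\label{hopf}
Let $\vt_0$ be a singular direction. Suppose that $\phi\ne0$ on $J\times[\tau_1,\tau_2]$, where $J$ is a one-sided punctured neighbourhood of $\vt_0$. Then $\vt_0$ is not a multiple zero at time $\tau_2$.
\end{lemma}

\begin{proof}
We may assume that $\phi>0$. First let $\vt_0=0$ and $J=(0,\vt_1]$, and fix $\tau_0\in(\tau_1,\tau_2)$.

In case (P), let $y_1(\vt,\tau)$ be the first component of $Dv$, and let $y_*=y_1(0,\tau_0)$. Consider the sheared solution
\[
v_\ep(w,\tau)=v(w'-\ep w'',w'',\tau)+\ep y_*w''=v+\ep\sin\vt\,\big(y_*-y_1+o(1)\big),
\]
where $o(1)$ is uniform as $\ep\to0$. Note that $y_1(0,\tau)=v(e',\tau)$ is strictly decreasing in $\tau$. In case (R), consider instead the solution
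\[
v_\ep(w,\tau)=v\big(w',e^\ep w'',\tau_0+e^{-(2k+q)\alpha\ep}(\tau-\tau_0)\big).
\]
In both cases $v_\ep\le v$ at time $\tau_1$ on an interval $[0,\vt_2]$ independent of small $\ep>0$; in case (R) this follows from (A2). In case (P) we also have $v_\ep=v$ at $\vt=0$. Since $\phi>0$ on $J\times[\tau_1,\tau_2]$, Lemma \ref{comp} gives $v_\ep\le u$ on $[0,\vt_1]\times[\tau_1,\tau_2]$ for small $\ep$.

At time $\tau_2$, it follows in case (P) that $\phi$ is at least a positive multiple of $\vt$ near $0$, and in case (R) that $\phi>0$ at $0$.

The other configurations in case (P) follow by reflection. For $\vt_0=\frac\pi2$ in case (R), dilate $w'$ in place of $w''$, and replace $2k+q$ by $2l$.
\end{proof}

Let $\zeta(\phi,\tau)$ be the number of sign changes of $\phi(\cdot,\tau)$ on $\Gamma$. It is lower semicontinuous under uniform convergence, and in case (P) it is even when finite. Put $\zeta_0=4$ in case (P), and $\zeta_0=1$ in case (R).

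\begin{lemma}\label{sturm}
Let $\phi=u-v$ be the difference of two solutions.
\begin{enumerate}
\item[(i)] $\zeta$ is nonincreasing in time. If $\phi$ vanishes identically at one time, it does so at all later times.
\item[(ii)] Suppose that $\phi(\cdot,\tau_0)$ has a multiple zero in a regular arc on which it does not vanish identically. If $\tau_1<\tau_0<\tau_2$ and $\zeta(\phi,\tau_1)<\infty$, then $\zeta(\phi,\tau_2)<\zeta(\phi,\tau_1)$.
\item[(iii)] If $\zeta<\infty$ and $\phi(\cdot,\tau)\not\equiv0$ throughout an open time interval, then $\phi$ has no multiple zeros at some time in that interval.
\item[(iv)] If $u,v\in\cA$ and $\phi(\cdot,\tau)\not\equiv0$, then $\zeta(\phi,\tau)\ge\zeta_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By Lemma \ref{comp}, each component of $\{\phi\ne0\}$ in $\Gamma\times[\tau_1,\tau_2]$ meets the time $\tau_1$. Points of alternating sign at time $\tau_2$ can thus be joined to time $\tau_1$ by paths of constant sign. Paths of opposite sign cannot cross, so the alternation is preserved, as in \cite{Ma}. The second assertion is immediate from Lemma \ref{comp}.

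(ii) On a regular arc, $u$ and $v$ are smooth solutions of an analytic parabolic equation, so they are analytic in $\vt$ \cite{Fr}. The zero is therefore isolated, and it lies in a small interval at whose ends $\phi\ne0$ for times near $\tau_0$. There $\phi$ solves a linear uniformly parabolic equation with smooth coefficients. By Angenent's theorem \cite{Ang}, the number of zeros in the interval is finite and nonincreasing, and it drops strictly across any time at which there is a multiple zero. In particular the zeros are simple at nearby times other than $\tau_0$, so the number of sign changes in the interval drops. Outside the interval this number cannot increase, by the argument for (i).

(iii) Shrink the time interval so that $\zeta$ is constant. If at some time neither singular direction is a multiple zero, then $\phi$ does not vanish identically on any regular arc, and (ii) gives the conclusion.

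Otherwise the interval is covered by two closed sets, and so one singular direction $\vt_0$ is a multiple zero throughout a subinterval. On a smaller subinterval there is a regular arc on which $\phi$ is never identically zero, and $\vt_0$ is an endpoint of this arc. Choose a time at which the number of sign changes on the arc is largest, and points of alternating sign which realize it. Let $\vt_1$ be the one nearest to $\vt_0$. By maximality, $\phi$ does not change sign between $\vt_0$ and $\vt_1$ at nearby times. By the strong maximum principle it does not vanish there. This contradicts Lemma \ref{hopf}.

(iv) Let $\ell$ be a linear function, with $\ell=0$ in case (R). We claim that at each time, $\phi-\ell$ either changes sign or vanishes identically. If not, then by (i) and (iii) it has a strict sign at a slightly later time, say $u\ge\ell+(1+\ep)v$. The right side is a time slice of a solution which survives beyond time $0$. This contradicts Lemma \ref{comp}, since $u\to0$. The claim settles case (R).

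In case (P) it remains to exclude $\zeta=2$. By (iii) we may assume that $\phi$ has exactly two zeros, both simple, at some time $\tau_1$. Then there is $\eta>0$ such that $\zeta(\phi-\ell,\tau)\le2$ whenever $|D\ell|\le\eta$ and $\tau\ge\tau_1$. Let $\tau_*$ be the first time at which $\phi\equiv0$, or $\tau_*=0$ if there is none. Since $D\phi\to0$ as $\tau\uparrow\tau_*$, we can choose $\tau_0\in(\tau_1,\tau_*)$ at which $|D\phi|\le\eta$.

The function $\phi(\cdot,\tau_0)$ is not linear, for by (i) it would then remain equal to the same nonzero linear function. Being $C^1$, it is not linear on one of the two regular arcs. Let $\ell$ be its tangent linear function at a point of that arc. By (ii), $\zeta(\phi-\ell,\tau)=0$ for $\tau$ just after $\tau_0$, although $\phi-\ell\not\equiv0$. This contradicts the claim.
\end{proof}

\section{Convergence to the self-affine shape}

\begin{theorem}\label{liouville}
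For any $u,v\in\cA$ there is a unique $h\in H$ such that $u=h\cdot v$.
\end{theorem}

\begin{proof}
For $u,v\in\cA$ and $\tau<0$, define
\[
B(u,v,\tau)=\{h\in H:\ \zeta(u-h\cdot v,\tau)>\zeta_0\}.
\]
This set is open, and it decreases as $\tau$ increases.

\emph{Step 1. For normalized $u$ and $v$, the set $B(u,v,-1)$ lies in a fixed compact subset of $H$.}

Let $s_1\ge s_2$ be the singular values of $h$ on the plane spanned by $e'$ and $e''$. As $h$ leaves every compact subset of $H$, the relation $a^{2l}b^{2k+q}=1$ shows that $s_1\to\infty$. The same applies to $h^{-1}$, so $s_2\to0$. In suitable orthonormal coordinates on this plane, the body of $h\cdot v$ contains the points $(\pm cs_1,0)$ and lies in the strip $|y_2|\le Cs_2$.

Let the unit vector $(w_1,w_2)$ be a zero of $u-h\cdot v$, and let $(y_1,y_2)$ be the gradient of $h\cdot v$ there. Then $|w_1|\le C/s_1$ and $y_1w_1=u-y_2w_2\ge c$. So $w_1w_2\ne0$, and the angular derivative $-y_1w_2+y_2w_1$ of $h\cdot v$ is large, with the sign of $-w_1w_2$. The derivative of $u$ is bounded. Hence each open quadrant contains at most one zero, and $\zeta\le\zeta_0$.

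\emph{Step 2. All the sets $B(u,v,\tau)$ are empty.}

Suppose not, and put
\[
m=\sup\Big\{\log\frac{a(h^+)}{a(h^-)}:\ h^\pm\in B(u,v,\tau),\ u,v\in\cA,\ \tau<0\Big\}.
\]
Since the sets are open, $m>0$. The map $h\mapsto a(h)$ is a homomorphism, and
\[
B(h_1\cdot u,h_2\cdot v,\tau)=h_1B(u,v,\tau)h_2^{-1}\qquad(h_1,h_2\in H).
\]
Dilations commute with $H$. We may therefore restrict the supremum to $\tau=-1$ and to normalized $u$ and $v$. By Step 1, $m<\infty$. By Lemma \ref{compact}, a maximizing sequence $(u_j,v_j,h_j^\pm)$ subconverges to some $(u,v,h^\pm)$ with $a(h^+)=e^ma(h^-)$.

Let $\phi=u-h^+\cdot v$ and $\tau<-1$. If $\zeta(\phi,\tau)>\zeta_0$, then a fixed neighbourhood of $h^+$ lies in $B(u_j,v_j,\tau)$ for large $j$. This set also contains $h_j^-$, which contradicts the definition of $m$. Thus $\zeta(\phi,\tau)\le\zeta_0$ for all $\tau<-1$.

If $\phi$ did not vanish identically on $(-\infty,-1)$, then by Lemma \ref{sturm}(iii) it would have no multiple zeros at some $\tau<-1$. By $C^1$ convergence we would have $\zeta(u_j-h_j^+\cdot v_j,\tau)\le\zeta_0$ for large $j$. This is impossible, since $h_j^+\in B(u_j,v_j,-1)\subset B(u_j,v_j,\tau)$.

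So $u=h^+\cdot v$ for $\tau<-1$, and in the same way $u=h^-\cdot v$. Evaluating at $e'$ gives $a(h^+)=a(h^-)$, contrary to $m>0$.

\emph{Step 3. Conclusion.}

By Step 2 and Lemma \ref{sturm}(iv), at any given time two elements of $\cA$ either coincide or have exactly $\zeta_0$ sign changes. Fix $u$, $v$ and a time $\tau_0$.

In case (R), $H$ is a line. The elements $h$ for which $u-h\cdot v$ changes from positive to negative form an open set, and so do those for which it changes from negative to positive. The two sets are disjoint, and each contains one end of $H$. Some $h$ belongs to neither, and then $u=h\cdot v$ at time $\tau_0$.

In case (P), choose the parameters $b$ and $p$ of $h$ so that the two curves meet the positive $X''$-axis at the same point, with the same tangent. Then $u-h\cdot v$ has a multiple zero in the upper regular arc. If the two bodies differ at $\tau_0$, then $\zeta=4$ at all nearby times. So by Lemma \ref{sturm}(ii), in every case $u=h\cdot v$ on the upper arc. Likewise $u=\tilde h\cdot v$ on the lower arc for some $\tilde h\in H$. Both $h$ and $\tilde h$ map $Dv(e')$ to $Du(e')$. An element of $H$ is determined by the image of one point with $X'\ne0$, so $h=\tilde h$.

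In both cases $h$ is unique, and by Lemma \ref{sturm}(i) the same $h$ works at all later times. Hence it does not depend on $\tau_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{shape}]
Take a collapsing solution and any sequence $\tau_j\to T$. Let $a_j>b_j$ be the long and short semi-axes of $E_{\tau_j}$. Let $L_j$ be the map $\operatorname{diag}(a_j^{-1}I_l,b_j^{-1}I_k)$, preceded in case (P) by a rotation, which takes $E_{\tau_j}$ to the unit ball. Put
\[
u_j(w,\tau)=u(L_j^Tw,T+\mu_j\tau),\qquad\mu_j=(a_j^{2l}b_j^{2k+q})^\alpha .
\]
Then $u_j$ solves \eqref{lim} with $\ep_j=b_j/a_j\to0$. By Proposition \ref{bounds}, $\mu_j\asymp T-\tau_j$, and (A2) holds for $-T/(4\mu_j)\le\tau<0$. Together with \eqref{ell}, this shows that $u_j$ is normalized. By Lemma \ref{compact}, a subsequence converges to an element of $\cA$.

Apply this first to a very eccentric $O(l)\times O(k)$-invariant ellipsoid with its short axes in $\R^k$. By \eqref{FR} and Lemma \ref{prod}, $\cR$ remains large, so the solution collapses with its short axes in the same factor. We obtain an invariant element of $\cA$, whose bodies we denote by $\Sigma_\tau$. Put $\Sigma=\Sigma_{-1}$.

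Theorem \ref{liouville}, applied to this solution and its dilates, gives for each $\mu>0$ an element $g_\mu\in G$ such that
\[
\chi(g_\mu)=\mu,\qquad\Sigma_{\mu\tau}=g_\mu\Sigma_\tau\quad\text{for all }\tau<0 .
\]
The point with normal $e'$ stays on the $e'$-axis, so $g_\mu$ is diagonal. Its entries are continuous and multiplicative in $\mu$. Therefore
\[
\Sigma_\tau=\operatorname{diag}\big(|\tau|^{\gamma_1}I_l,\,|\tau|^{\gamma_2}I_k\big)\,\Sigma,\qquad2l\gamma_1+(2k+q)\gamma_2=\beta .
\]
The exponents are positive by (A2), and the limiting flow at $\tau=-1$ is \eqref{profile}.

Return to an arbitrary collapsing solution. By Theorem \ref{liouville}, each limit of the $u_j$ has bodies $h\Sigma_\tau$ for some $h\in H$. So along a subsequence of any sequence $\tau_j\to T$, the bodies $L_j\Omega_{\tau_j}$ converge to a linear image of $\Sigma$. The Hausdorff distance from $\Sigma$ to the set of linear images of $\Omega_\tau$ therefore tends to zero, which gives the maps $L_\tau$.

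Since $\ep_j\to0$, the quantity $a_j^{-1}\operatorname{diam}\Omega_{T+\mu_j\tau}$ converges to the diameter of the projection of $h\Sigma_\tau$ onto $\R^l$. This is a constant multiple of $|\tau|^{\gamma_1}$. Similarly, the volume of $h\Sigma_\tau$ is a constant multiple of $|\tau|^{l\gamma_1+k\gamma_2}$. As the sequence was arbitrary,
\[
\frac{\operatorname{diam}\Omega_{(T+\tau)/2}}{\operatorname{diam}\Omega_\tau}\to2^{-\gamma_1},\qquad
\frac{V((T+\tau)/2)}{V(\tau)}\to2^{-l\gamma_1-k\gamma_2}\qquad(\tau\to T).
\]
Iterating, and using monotonicity and $V\asymp\rho_+^l\rho_-^k$, we obtain the rates for $\rho_\pm$. Theorem \ref{dich}(b) now gives $\gamma_2-\gamma_1\ge\delta$. Since $2l+2k+q=\beta+n$, the number $\frac1{1+n\alpha}=\frac\beta{\beta+n}$ is a weighted mean of $\gamma_1$ and $\gamma_2$, and so lies strictly between them.
\end{proof}

Andrews \cite{A03} proved that for $0<\alpha<\frac13$ the closed embedded solitons in the plane are, up to similarity, the circle and one curve with $j$-fold symmetry for each integer $3\le j<\sqrt{1+1/\alpha}$. Combining this with Theorems \ref{dich}, \ref{generic} and \ref{shape} gives the following.

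\begin{corollary}\label{curves}
Let $n=1$ and $0<\alpha<\frac13$. Every solution of \eqref{flow} converges either, after dilation, to one of these finitely many solitons, or, after linear rescaling, to the curve $\partial\Sigma$. The second alternative holds for an open dense set of initial curves.
\end{corollary}

\end{document}
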